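# The codimension-five conjecture for limits of Einstein 5-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a noncollapsed limit of Einstein 5-manifolds is a real-analytic orbifold outside a closed countable set, as conjectured by Huang and Ozuch. The main step shows that two nearby singular points with the same tangent cone $\mathbb R\times\mathbb R^4/\Gamma$ are joined by a geodesic of orbifold points.

## 1. Results

An *Einstein limit* is a pointed Gromov–Hausdorff limit $X$ of complete Einstein 5-manifolds with bounded Einstein constants and $\operatorname{Vol}B_1(p_i)\ge v>0$. We write $\Lambda$ for its Einstein constant and $\mathcal S$ for its singular set. For a nontrivial finite group $\Gamma\subset O(4)$ acting freely on $S^3$, put $\mathcal C=\mathbb R\times\mathbb R^4/\Gamma$, with origin $o$.

### Previous results

In dimension four, the corresponding limits are orbifolds [An, BKN, T, CN]. In every dimension the singular set has codimension at least four [CN] and is rectifiable [JN, CJN]. Rectifiability allows Cantor sets, which do occur under lower curvature bounds [LN].

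The best results in dimension five are due to Huang and Ozuch [HO]. We use three of them.

* **(H1)** If a metric cone is a noncollapsed limit of 5-manifolds with $|\mathrm{Ric}|\to0$ and is sufficiently close to $\mathcal C$, then it is isometric to $\mathcal C$.
* **(H2)** $\mathcal S=\mathcal S^0\sqcup\bigsqcup_\Gamma\mathcal S^1_\Gamma$, where $\mathcal S^0$ is countable and $\mathcal S^1_\Gamma$ consists of the points whose unique tangent cone is $\mathbb R\times\mathbb R^4/\Gamma$.
* **(H3)** An open rectifiable arc in $\mathcal S^1_\Gamma$ is a geodesic, and $X$ is a real-analytic Einstein orbifold near it.

Let $\mathcal R_{\rm orb}$ be the open set consisting of the regular points and the points on such arcs, and let $\mathcal S_{\rm orb}=X\setminus\mathcal R_{\rm orb}$. Huang and Ozuch show that $\mathcal S_{\rm orb}$ is a countable union of bi-Lipschitz copies of nowhere dense subsets of $\mathbb R$. This leaves open even Cantor sets of positive length.

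Their *codimension-5 conjecture in dimension 5* states that $\mathcal S_{\rm orb}$ is countable. They also ask whether accumulating points of the top stratum must lie on a common singular curve.

### New results

**Theorem 1.** Let $X$ be a five-dimensional Einstein limit.

1. Near any $p\in\mathcal S^1_\Gamma$, the set $\mathcal S^1_\Gamma$ is $\{p\}$, a geodesic ending at $p$, or a geodesic through $p$.
2. $\mathcal S_{\rm orb}$ is countable. Thus, outside a closed countable set, $X$ is a real-analytic Einstein orbifold whose singular set consists of geodesics.

Part 2 proves the conjecture. Part 1 answers the question within each stratum $\mathcal S^1_\Gamma$. Both come from the following statement, in which closeness refers to a fixed metric for pointed Gromov–Hausdorff convergence.

**Theorem 2.** For each $\Gamma$ there is $\delta>0$ with the following property. Let $p\ne q$ be points of an Einstein limit with $|\Lambda|d(p,q)^2\le\delta$. Suppose that $(X,d/s,p)$ and $(X,d/s,q)$ are $\delta$-close to $(\mathcal C,o)$ for all $0<s\le d(p,q)$. Then $p$ and $q$ are joined by a rectifiable arc whose interior lies in $\mathcal S^1_\Gamma$.

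The proof of Theorem 2 does not use [HO]. We do not decide whether $\mathcal S^1_\Gamma$ can have isolated points, and we make no claim in higher dimensions.

### Method

We follow the scheme that Streets [S], building on Cheeger–Tian [CT], used for point singularities of Bach-flat metrics. One fixes a gauge near a flat cone, uses the divergence condition to exclude slowly decaying solutions of the linearized equation, and improves the nonlinear decay.

We apply this along the line from $p$ to $q$. It shows that a bubble of width $\lambda$ changes the metric by $O(\lambda^4)$ in a weak norm, relative to a smooth background. The background plays the role of Almgren's center manifold.

The new ingredient is that, at order $\lambda^4$, Bochner's formula makes the width of the bubble a convex function along the line. Since the width vanishes at both ends, there is no bubble. Our measure of width is modelled on the renormalized volume of Biquard–Hein [BH]. No classification or stability of bubbles is needed.

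## 2. Standard facts

We use the following properties of Einstein limits.

* **(F1)** The regular set is an open smooth Einstein manifold, and $\dim\mathcal S\le1$. Under noncollapsed convergence, volumes converge, and metrics converge smoothly near regular points of the limit [An, Co, CC, CN].
* **(F2)** The Bishop–Gromov ratio $V(x,s)$ is nonincreasing in $s$. If $\Lambda=0$ and $V(x,\cdot)$ is constant on $[s_1,s_2]$ with $s_1<s_2$, it is constant on $(0,s_2]$. If it is constant on $(0,\infty)$, the space is a cone with vertex $x$ [CC].
* **(F3)** The Poincaré and segment inequalities hold. If $B$ is closed and $\mathcal H^4(B)=0$, almost every pair of points is joined by a unique minimizing geodesic, which avoids $B$ [CC].
* **(F4)** Solutions of $\Delta u\in L^\infty$ satisfy the interior gradient estimate [J].

By (F1), $\mathcal S$ has zero capacity. If $\Delta u$ is Lipschitz, Bochner's formula with cutoffs and (F4) therefore give $\nabla^2u\in L^2_{\rm loc}$. The same cutoffs justify our integrations by parts across $\mathcal S$.

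Write points of $\mathbb R^5$ as $(t,z)\in\mathbb R\times\mathbb R^4$. Let $r=|z|$, and let $e$ be the Euclidean metric. We identify objects on $\mathcal C$ with $\Gamma$-invariant objects on $\mathbb R^5$. Since $\Gamma$ fixes no nonzero vector of $\mathbb R^4$, invariant vector fields are tangent to the axis $\{r=0\}$.

## 3. Coordinates between the two points

### Good points

Define
$$\mathfrak r(x)=\inf\{s>0:V(x,s)\le3/4\}.$$
On $\mathcal C$ we have $\mathfrak r\asymp r$. By (F1) and (F2), $\mathfrak r$ is continuous under convergence to $\mathcal C$. All scales considered below satisfy $|\Lambda|s^2\le1$.

Fix a small $\varepsilon>0$. A point $x$ with $0<\mathfrak r(x)<\infty$ is *good* if $(X,d/\mathfrak r(x),x)$ is $\varepsilon$-close to $(\mathcal C,x_0)$ for some $x_0$ with $\mathfrak r(x_0)=1$. Otherwise it is *bad*. Points with $\mathfrak r=0$ are neither.

We write $\varepsilon'$ for constants tending to zero with $\varepsilon$. At good points, $Q:=\mathfrak r^2|\mathrm{Rm}|\le\varepsilon'$.

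**Lemma 3.1.** There is $K_0$ such that, for small $\varepsilon$, every good point satisfies
$$Q(x)\le\tfrac12\sup\{Q(x'):d(x,x')\le K_0\mathfrak r(x),\ \mathfrak r(x')\ge\mathfrak r(x)/K_0\}.$$

*Proof.* Otherwise take counterexamples with $K_0\to\infty$ and $\varepsilon\to0$, scaled so that $\mathfrak r(x)=1$. The curvature of an Einstein metric is closed and coclosed. Hence $\mathrm{Rm}/Q(x)$ subconverges to a nonzero closed and coclosed tensor $R$ on $\mathbb R^5\setminus\{r=0\}$, with $|R|\le Cr^{-2}$.

Both equations extend across the axis, since a cutoff at radius $\tau$ causes an error $O(\tau)$. So $R$ is harmonic on $\mathbb R^5$. Its averages over large balls tend to zero, whence $R=0$, a contradiction. ∎

### The spindle

From now until Section 8, $(X,p,q)=(X_i,p_i,q_i)$ is a sequence satisfying the hypotheses of Theorem 2 with $\delta\to0$ and $d(p,q)=1$. We suppress $i$ and pass to subsequences freely. The symbol $o(1)$ refers to $i\to\infty$, and constants are independent of $i$.

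Put
$$\ell=t(1-t),\qquad D_\theta=\{0<t<1,\ r<\theta\ell\}.$$
At each dyadic distance from $p$ or $q$, (F1) gives an almost isometric embedding of an annulus of $\mathcal C$ with a thin neighborhood of the axis removed. At scale one, $q$ lies near the axis because $\mathfrak r(q)=0$. Consecutive embeddings differ by almost an isometry of $\mathcal C$.

Align these embeddings successively and interpolate. This gives coordinates on a copy of $(D_1\setminus D_\eta)/\Gamma$ in $X$, where $\eta\to0$ slowly. The tips correspond to $p,q$, and $r^k|\partial^k(g-e)|\to0$ uniformly for each $k$.

The *spindle* $\Omega^+$ is this region together with the thin part of $X$ that it encloses. Where no coordinates are available, $\ell$ means $d(\cdot,p)d(\cdot,q)$. The two meanings agree up to a bounded factor. Taking $\eta\to0$ slowly enough, every bad point in $\Omega^+$ has $\mathfrak r\le\eta\ell$. Set
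$$M=\sup\{\mathfrak r(x)\ell(x)^{-3/4}:x\in\Omega^+\text{ is bad}\},$$
with $M=0$ if there are no bad points. Our goal is to prove that $M=0$ for large $i$.

For a large constant $K_1$, define
$$\lambda=K_1\big((M\ell^{3/4})^{-1}+(\eta\ell)^{-1}\big)^{-1},$$
with $\lambda=0$ if $M=0$. Every point of $\Omega^+$ with $\mathfrak r>2\lambda/K_1$ is good. If $M>0$, then
$$\sup\frac\lambda\ell\to0,\qquad \inf\frac\lambda\ell>0\ \text{ for each }i,\qquad \frac34\le\frac{d\log\lambda}{d\log\ell}\le1.\tag{3.1}$$

**Lemma 3.2.** There are $\alpha\in(0,1)$ and $\varepsilon_i\to0$ such that the coordinates can be chosen on all of $\{\lambda<r<\ell\}$, with
$$|g-e|\le\varepsilon',\qquad r^k|\partial^kg|\le CW(r)\quad(1\le k\le6),$$
where
$$W(s)=\varepsilon'(\lambda/s)^\alpha+\varepsilon_i(s/\ell)^\alpha.$$
They are unchanged near $r=\ell$. If $M>0$, the function $t$ extends to the rest of $\Omega^+$, called the *core*, with local Lipschitz constant at most $C$. The part of the core over an interval of length $\lambda$ has diameter at most $C\lambda$.

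*Proof.* We first show that $Q\le CW(\mathfrak r)$ on $\{\mathfrak r>2\lambda/K_1\}$. This holds where $\mathfrak r\le C\lambda$, since $Q\le\varepsilon'$. It holds where $\mathfrak r\ge\ell/C$, since there $Q\to0$.

At any other point, $W(\mathfrak r)$ varies by a factor at most $3/2$ on the set in Lemma 3.1, provided $\alpha$ is small. Thus
$$\sup Q/W\le\max\{C,\tfrac34\sup Q/W\}.$$
The supremum is finite by (3.1), which proves the bound. If $M=0$, apply this with positive numbers tending to zero in place of $M$.

We now extend the coordinate map $\phi$ inward by a Reifenberg-type construction. Fix a small $\tau$. Suppose $\phi$ is defined and almost isometric down to $r=s/2$, where $s=\tau^j\ell/100$. Let
$$e_j=\sup_{s/2\le r\le2s}\ \sum_{k=2}^{7}s^{k-1}|\nabla^k\phi|.$$
Choose points on this layer at spacing comparable to $s$. They are good, so each lies in a block modelled on
$$\{|t|<10s,\ \tau s/10<r<10s\}/\Gamma.$$

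Block coordinates can be chosen in which the metric is $C_\tau\bar Q$-close to $e$ in scaled $C^8$. Here $\bar Q$ bounds $Q$ on slightly larger blocks. Indeed, normal coordinates on small balls have this accuracy. They can be aligned and patched on the simply connected cover of the block. The deck action is then $C_\tau\bar Q$-close to an isometric action [GKR], and averaging makes the coordinates equivariant.

On the old layer in each block, $\phi$ is within $s(Ce_j+C_\tau\bar Q)$ of an affine map, in scaled $C^7$. By averaging, this map is equivariant, so it preserves the axis. Patch these affine maps using cutoffs in the blocks' $t$-coordinates, and patch the result to $\phi$ across $s/2<r<s$.

All the cutoffs have scale $s$. On the new layer we therefore have
$$s^{k-1}|\nabla^k\phi|\le Ce_j+C_\tau\bar Q,$$
with $C$ independent of $\tau$. Taking $\tau$ small gives
$$e_{j+1}\le\tfrac12e_j+C_\tau\bar Q.$$
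This estimate is local: it involves only points within distance $Cs$. Decrease $\alpha$ so that $\tau^\alpha>3/4$. Since $e_0=o(1)$, induction gives $e_j\le CW(s)$ locally along the layer.

The sum of $W$ over the layers is at most $\varepsilon'$. Radial integration of $\nabla(\phi^*e)$ therefore keeps $\phi$ almost isometric. It stays injective because it is close to an isometry on each block. This closes the induction.

The remaining points lie in the good balls used at the last step. This gives the diameter bound, and a partition of unity on these balls extends $t$. ∎

Suppose $M=0$. Then the coordinates cover $0<r<\ell$, and locally $|\partial g|\le Cr^{\alpha-1}$. So $g$ extends continuously to the axis. The complement of the chart in $\Omega^+$ is the Lipschitz image of the axis. By (F3), $X$ is locally the metric completion of the chart. Consequently:

$$\text{If }M=0,\text{ then }\mathcal S\cap\Omega^+\text{ is a rectifiable open arc in }\mathcal S^1_\Gamma\text{ from }p\text{ to }q.\tag{3.2}$$

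In Sections 4–7 we assume $M>0$ for all $i$ and derive a contradiction.

## 4. A smooth background

### Localization

Put $\sigma=t/(1-t)$. The $j$-th *piece* of a domain is its part where $2^{j-1}<\sigma<2^{j+1}$. A *unit piece* is a piece rescaled so that $\ell\asymp1$. On it, $\lambda$ denotes the rescaled width, which tends to zero. Our estimates are uniform over all pieces.

Fix $\theta$ small, depending only on $\Gamma$, and then fix $\varepsilon$ small. For $\theta'\in\{\theta,2\theta\}$, the functions
$$\sigma^{\pm100}\big(2-r^2/(\theta'\ell)^2\big)\tag{4.1}$$
are strict supersolutions of $\Delta$ on $D_{\theta'}$. Hence the solution of a Dirichlet problem with source in piece $j$ decays like $2^{-100|j-j'|}$ on piece $j'$.

Schauder estimates and a Neumann series give the same decay for systems whose scaled coefficients are close to those of $\Delta$. Estimates with weights varying by at most $C2^{20|j-j'|}$ can therefore be proved one piece at a time.

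### Harmonic coordinates

Interpolate between $g$ and $e$ on $\lambda<r<2\lambda$. This gives a smooth invariant metric $\hat g$ on $D_1$. With $\varrho=(r^2+\lambda^2)^{1/2}$,
$$|\hat g-e|\le\varepsilon',\qquad\varrho^k|\partial^k\hat g|\le CW(\varrho)\quad(1\le k\le4).\tag{4.2}$$

Solve $\Delta_{\hat g}(x+\xi)=0$ on $D_{2\theta}$ with $\xi=0$ on the boundary. On a unit piece the source is $O(W(\varrho)/\varrho)$. For the flat Laplacian, sources at distance about $s\ge\varrho$ contribute $O(s^{1-k}W(s))$ to $\partial^k\xi$. Dyadic summation and Schauder estimates give
$$|\xi|=o(1),\qquad|\partial\xi|\le\varepsilon',\qquad\varrho^k|\partial^{k+1}\xi|\le CW(\varrho)\quad(1\le k\le4).$$
The operator $\Delta_{\hat g}-\Delta$ is small in the corresponding Hölder norms, so these estimates hold for the actual problem.

Thus $x+\xi$ is an equivariant change of coordinates preserving (4.2). We use these coordinates from now on. After multiplying $\lambda$ by a constant, we have $\hat g=g$ on $r\ge\lambda$, and the core has the same properties as before.

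Let $D=D_\theta$. Near its lateral boundary, $g\to e$ smoothly on unit pieces, by elliptic regularity.

### The background equation

Use the Landau–Lifshitz variable $\mathfrak g=(\det\hat g)^{1/2}\hat g^{-1}$. The gauge condition is the linear equation $\partial_a\mathfrak g^{ab}=0$. In this gauge the Einstein equation is
$$\mathcal E(\mathfrak g):=\mathfrak g^{ab}\partial_a\partial_b\mathfrak g+\mathcal Q(\mathfrak g,\partial\mathfrak g)+\Lambda P(\mathfrak g)=0,$$
with $\mathcal Q$ quadratic in $\partial\mathfrak g$. Here $\mathcal E(\mathfrak g)$ vanishes for $r\ge\lambda$ and is $O(\lambda^{-2})$ elsewhere.

By the contraction principle, solve
$$\mathcal E(\mathfrak g_0)=0\text{ in }D,\qquad\mathfrak g_0=\mathfrak g\text{ on }\partial D.$$
The corresponding invariant metric $g_0$ tends smoothly to $e$ on unit pieces. Set
$$h=\mathfrak g-\mathfrak g_0,\qquad\beta=\operatorname{div}\mathfrak g_0=-\operatorname{div}h.$$

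The metric $g_0$ need not be Einstein. However, $\mathrm{Ric}(g_0)-\Lambda g_0$ is linear in $\beta$ and $\partial\beta$. By the Bianchi identity, on unit pieces
$$\Delta\beta=o(1)*\partial^2\beta+o(1)*\partial\beta+o(1)*\beta,\tag{4.3}$$
where the coefficients tend to zero smoothly.

**Lemma 4.1.** For $k\le2$, $\ \varrho^k|\partial^kh|\le C(\lambda/\varrho)^{5/2}$.

*Proof.* Subtracting the equations for $\mathfrak g$ and $\mathfrak g_0$ gives a linear elliptic system for $h$. By Schauder estimates it suffices to treat $k=0$.

The number $N=\sup|h|(\varrho/\lambda)^{5/2}$ is finite by (3.1). Suppose $N\to\infty$, and choose $x_i$ where the weighted value is at least $N/2$. By symmetry assume $t(x_i)\le1/2$. Since $h$ is bounded, $\varrho/\lambda\to\infty$ at $x_i$.

Rescale by $\varrho(x_i)$ and divide $h$ by $|h(x_i)|$. We obtain a nonzero limit $h_\infty$, with convergence in $L^1_{\rm loc}$ across the axis. There are two cases.

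* If $\varrho/\ell\to0$ at $x_i$, the domain is $\mathbb R^5$ and $|h_\infty|\le Cr^{-5/2}$.
* Otherwise the domain is a dilate of $D$ or the cone $\{r<\theta t\}$. The limit vanishes on the lateral boundary, and $|h_\infty|\le C\big((\ell^{3/4}+\ell)/r\big)^{5/2}$.

By (4.2), the unnormalized $h$ tends to a constant off the axis. The decay bound or the boundary condition makes this constant zero. Hence $h_\infty$ is harmonic off the axis.

The distribution $S=\Delta h_\infty$ is supported on the axis, and is divergence free by (4.3). It annihilates test tensors vanishing on the axis, since localizing such a tensor to $r<\tau$ gives a pairing $O(\tau^{1/2})$. Thus $S=m(t)\delta(z)$. The equation $\operatorname{div}S=0$ now forces
$$S=m_0\,\delta(z)\,\partial_t\otimes\partial_t$$
for a constant $m_0$.

Test against a bump function of scale $s$. In the first case $|m_0|s\le Cs^{1/2}$ for large $s$. In the second, testing near the tip gives $|m_0|s\le Cs^{19/8}$ for small $s$. So $m_0=0$, and $h_\infty$ is harmonic everywhere.

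It vanishes by the mean value property in the first case, and by the barriers (4.1) in the second. This is a contradiction. ∎

In particular, on a unit piece,
$$\int\big(|h|^2+\varrho^2|\partial h|^2\big)\le C\lambda^4.\tag{4.4}$$
We need the same order for terms linear in $h$.

**Lemma 4.2.** For a tensor $\xi$ supported over a unit piece, not necessarily vanishing on $\partial D$,
$$\Big|\int_Dh\cdot\xi\Big|\le C\lambda^4\|\xi\|_{C^{1/2}}.$$
Moreover, $|\mathrm{Ric}(g_0)-\Lambda g_0|\le C\lambda^4$ on unit pieces of $D_{\theta/2}$.

*Proof.* Let $N$ be the best constant in the first inequality, over all pieces. It is finite by (3.1). Since $\beta=-\operatorname{div}h$, interior estimates for (4.3) give
$$\|\beta\|_{C^2}\le CN\lambda^4,\qquad|\Delta\beta|\le o(1)N\lambda^4\tag{4.5}$$
on unit pieces of $D_{\theta/2}$. It therefore suffices to bound $N$.

Let $\mathcal L$ be the linearization of $\mathcal E$ at $\mathfrak g_0$. The scaled coefficients of $\mathcal L-\Delta$ tend to zero smoothly. Lemma 4.1 gives $|\mathcal Lh|\le C\lambda^5\varrho^{-7}$. Writing $\ell_j,\lambda_j$ for the sizes on piece $j$, we obtain
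$$\int_{\text{piece }j}r^2|\mathcal Lh|\le C\lambda_j^4\ell_j.\tag{4.6}$$

Take $\xi$ of norm one on a unit piece $j_0$. We may assume that $\xi$ is invariant and symmetric, and that $j_0\le0$. Solve $\mathcal L^*\zeta=\xi$ with zero boundary values. Then $\zeta$ decays like $2^{-100|j-j_0|}$ in scaled $C^{2,1/2}$, and
$$\int h\cdot\xi=\int\mathcal Lh\cdot\zeta.$$

We construct a vector field $Y$ such that $\zeta-L_Ye=O(r^2)$, where $L_Y$ is the Lie derivative. Let the index $0$ refer to $t$, and let $k,l$ refer to $z$. Invariance gives $\zeta_{0k}=\partial_k\zeta_{00}=0$ on the axis. Prescribe there
$$Y_k=\partial_kY_0=0,\qquad Y_0'=\tfrac12\zeta_{00},\qquad\partial_lY_k=\tfrac12\zeta_{kl}+\omega_{kl},$$
$$\omega_{kl}'=\tfrac12(\partial_l\zeta_{0k}-\partial_k\zeta_{0l}),\qquad
\partial_k\partial_lY_a=\tfrac12(\partial_k\zeta_{al}+\partial_l\zeta_{ak}-\partial_a\zeta_{kl}).$$
Integrate the two ordinary differential equations from the tip $q$, with zero initial values. These prescriptions make $L_Ye$ and $\zeta$ agree to first order on the axis.

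The prescribed normal derivatives of order $n\le2$ lie in $C^{3-n,1/2}$. The trace extension theorem for Hölder spaces [St, Ch. VI] gives $Y\in C^{3,1/2}$ with these derivatives, supported in $D_{\theta/2}$. Its scaled norm on piece $j$ is at most $Ca_j$, where
$$a_j=1\quad(j\le j_0),\qquad a_j=2^{-90(j-j_0)}\quad(j>j_0).$$
On that piece, $|\zeta-L_Ye|\le Ca_jr^2\ell_j^{-3}$. Also,
$$\int\mathcal Lh\cdot L_Ye=2\int\Delta\beta\cdot Y+\int h\cdot(\mathcal L-\Delta)^*L_Ye.$$
Cutoffs at the tips cause errors $O(\ell^2)$ and can be removed.

Using (4.5), (4.6) and the definition of $N$, we conclude that
$$\Big|\int h\cdot\xi\Big|\le(C+o(1)N)\sum_ja_j\lambda_j^4\ell_j^{-2}.$$
For $j\le j_0$, (3.1) gives $\lambda_j^4\ell_j^{-2}\le C\lambda_{j_0}^4\ell_j$. The whole sum is therefore at most $C\lambda_{j_0}^4$. Hence $N\le C+o(1)N$. ∎

## 5. Comparing integrals on $X$ and on the background

Let $\Omega\subset X$ be the region enclosed by $r=\theta\ell$. Let $\chi=\chi(r/\lambda)$ vanish on the core and for $r\le2\lambda$, and equal one for $r\ge3\lambda$. Let $\mathcal K$ be the union of the core and $\{r\le3\lambda\}$. Its volume in a unit piece is $O(\lambda^4)$.

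An invariant function $F$ on $D$ gives a function $\tilde F=F(t,\chi z)$ on $\Omega$. Put $\varrho=\lambda$ on the core.

We need two inequalities. The first is
$$\int\varrho^{-2}\varphi^2\le C\int\big(|\nabla\varphi|^2+\varphi^2\big),\tag{5.1}$$
on a tube of fixed radius in a unit piece, with a slightly larger tube on the right. It follows from Hardy's inequality in $z\in\mathbb R^4$ on $r>\lambda$, and from the Poincaré inequality on balls of radius $C\lambda$ covering the core.

The second is
$$\int_\Omega\ell^{-2}\varphi^2\le C_0\theta^2\int_\Omega|\nabla\varphi|^2\qquad(\varphi\in H^1_0(\Omega)),\tag{5.2}$$
with $C_0$ independent of $\theta$. It follows from the Poincaré inequality on balls of radius $10\theta\ell$, a definite fraction of which lies outside $\Omega$.

### Two functions

The axis is a geodesic of $g_0$, being the fixed set of $\Gamma$. Let $y_0$ be the Fermi arclength coordinate along it, and let $w_0$ be half the squared distance to it. Put $f_0=y_0^2/2+w_0$. The tensors
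$$H_0=\nabla_0^2y_0,\qquad U_0=\nabla_0^2f_0-g_0$$
vanish on the axis.

On a unit piece we translate $t$ to be bounded and choose the additive constant in $y_0$ accordingly. Then $y_0\to t$, $w_0\to r^2/2$ and $H_0,U_0\to0$ smoothly.

For $u_0\in\{y_0,f_0\}$, define $u\in\{y,f\}$ on $\Omega$ by
$$\Delta u=\widetilde{\Delta_0u_0},\qquad v:=u-\tilde u_0\in H^1_0(\Omega).$$
Put $w=f-y^2/2$. Adding a constant $k$ to $y_0$ replaces $(y,f)$ by $(y+k,\ f+ky+k^2/2)$ and leaves $w$ unchanged.

Below, $m$ is a sufficiently large fixed integer.

**Lemma 5.1.** On a unit piece,
$$\|v\|_{H^1}\le C\lambda^2,\qquad\Big|\int v\tilde\xi\Big|\le C\lambda^4\|\xi\|_{C^m}$$
for invariant functions $\xi$ supported there. Inside $r=3\theta\ell/4$, including the core, $|\nabla u|\le C$ and $v\to0$ uniformly. Away from the axis, $v/\lambda^2\to0$ in $C^2_{\rm loc}$.

*Proof.* Define
$$R_{u_0}(\varphi)=\int_\Omega\langle\nabla\tilde u_0,\nabla\varphi\rangle+\widetilde{\Delta_0u_0}\,\varphi=-\int_\Omega\langle\nabla v,\nabla\varphi\rangle.$$
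Subtract the background identity tested against $\chi\varphi$. For $\varphi\in H^1_0(\Omega)$ supported in a unit piece, (4.4) and (5.1) give
$$|R_{u_0}(\varphi)|\le C\int(|h|+1_{\mathcal K})\big(|\nabla\varphi|+|\varphi|/\varrho\big)\le C\lambda^2\|\varphi\|_{H^1}.$$

Now test against $\omega^2v$, where $\omega=\min(2^{-j}\sigma,2^j/\sigma)^{50}$, and sum over the pieces. Since $|\nabla\omega|\le C\omega/\ell$, inequality (5.2) absorbs the terms containing $\nabla\omega$ when $\theta$ is small. This proves the first estimate on piece $j$.

For the second, solve $\Delta_0\zeta=\xi$ with zero boundary values, and define $R_\zeta$ by the same integral as $R_{u_0}$. Then
$$\int v\tilde\xi=R_\zeta(v)+R_{u_0}(\tilde\zeta).$$
The first term is $O(\lambda^2\cdot\lambda^2)$. The background analogue of the second term is zero. The difference consists of a term linear in $h$ with smooth coefficients, a term $O(\int|h|^2)$, and an integral over $\mathcal K$. Each is $O(\lambda^4)$, by Lemma 4.2 and (4.4).

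The gradient bound is (F4), and uniform convergence follows from it. Away from the axis, $\Delta v=O(\lambda^{5/2})$ in $C^1$. So $v/\lambda^2$ is precompact in $C^2_{\rm loc}$, and its limit is zero by the second estimate. ∎

Now write $u=(y,f)$. Consider smooth invariant expressions
$$\Psi=\Psi_1(x,g,u,\partial u)+\Psi_2(x,g,u,\partial u)\cdot\nabla^2u,$$
supported in a unit piece of $D_{\theta/2}$, with $\Psi_2=0$ when $z=0$. Let $\|\Psi\|$ be the $C^m$ norm of the coefficients on the relevant bounded set.

**Lemma 5.2.**
$$\Big|\int_\Omega\chi\,\Psi[g,u]\,dV_g-\int_{D/\Gamma}\Psi[g_0,u_0]\,dV_{g_0}\Big|\le C\lambda^4\|\Psi\|.$$

*Proof.* Normalize $\|\Psi\|=1$. Absorb the volume density into $\Psi$ and expand about the background.

For $\Psi_1$, the quadratic remainder and the contribution of $\mathcal K$ are $O(\lambda^4)$. So are the terms linear in $h$ or $v$, by Lemmas 4.2 and 5.1.

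The remaining term is $\int\chi Z\cdot\partial v$ for a smooth invariant vector field $Z$. Since $Z$ is tangent to the axis, $Z\cdot\partial\chi$ is bounded and supported in $\mathcal K$. Integration by parts and Lemma 5.1 give $O(\lambda^4)$.

For $\Psi_2$, interior estimates on balls of radius comparable to $r$ give
$$\int_{r\ge2\lambda}r^2|\partial^2v|^2\le C\lambda^4$$
over the support of $\Psi$. Since $\Psi_2=O(r)$, this estimate and (4.4) bound all quadratic terms.

The new linear terms involve $\partial h$ or $\partial^2v$, with smooth coefficients that are $O(r)$. In the first, removing $\chi$ costs $O(\lambda^4)$, and we then integrate by parts and use Lemma 4.2. In the second, we integrate by parts once. The term containing $\partial\chi$ is at most $C\int_{\mathcal K}|\nabla v|\le C\lambda^4$, and the other term was treated above. ∎

For an intrinsic expression $\Psi$ in $g,y,f$, write
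$$[\Psi]=\int_\Omega\Psi[g,u]-\int_{D/\Gamma}\Psi[g_0,u_0].$$
First-order expressions are bounded on $\mathcal K$. Lemma 5.2 therefore gives $[\Psi]=O(\lambda^4)$ for them.

It gives $o(\lambda^4)$ if such an expression is multiplied by $\Lambda$, $\Delta y$, $\Delta f-5$, or a first derivative of these. Indeed, these factors are prescribed functions of $x$ tending to zero. We call such terms *negligible*.

A *test function* is a smooth compactly supported $G$ on $\mathbb R^2$ for which $G(t,r^2/2)$ has compact support in $D_{\theta/2}$. On $\Omega$ it means $G(y,w)$ near that support and zero elsewhere. This is well defined for large $i$ by Lemma 5.1.

### Bochner's formula

Put
$$H=\nabla^2y,\quad U=\nabla^2f-g,\qquad\hat H=H-\chi H_0,\quad\hat U=U-\chi U_0,$$
$$A_1=|\nabla y|^2-1,\qquad A_2=\langle\nabla y,\nabla f\rangle-y,\qquad A_3=|\nabla f|^2-2f.$$
Up to negligible terms,
$$\Delta A_1=2|H|^2,\qquad\Delta A_2=2\langle H,U\rangle,\qquad\Delta A_3=2|U|^2.\tag{5.3}$$
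The same formulas hold on the background, with an additional pointwise error $O(\lambda^4)$ from Lemma 4.2.

**Lemma 5.3.** For a test function $G$ on a unit piece and $S,S'\in\{H,U\}$:

1. $[G\langle S,S'\rangle]=\int G\langle\hat S,\hat S'\rangle+o(\lambda^4)$.
2. $\int G(|\hat H|^2+|\hat U|^2)=O(\lambda^4)$.
3. $[GA_kA_l]=o(\lambda^4)$.

*Proof.* Expand $\langle\hat S,\hat S'\rangle$. The tensors $S_0,S_0'$ vanish on the axis and tend to zero smoothly. By Lemma 5.2, each of the three products containing one of them, integrated against $G$, equals the background integral of $G\langle S_0,S_0'\rangle$ up to $o(\lambda^4)$. This proves (1).

Test (5.3) against $G$. The expressions $A_k\Delta G$ are of first order, up to negligible terms. So (2) follows from (1).

For (3), use
$$\nabla A_1=2H(\nabla y),\quad\nabla A_2=H(\nabla f)+U(\nabla y),\quad\nabla A_3=2U(\nabla f).$$
Let $A_{k,0}$ be the background value and $B_k=A_k-\tilde A_{k,0}$. By (2) and Lemma 5.1, $\|B_k\|_{H^1}\le C\lambda^2$ locally. Inequality (5.1) gives
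$$\int_{\varrho<\tau}B_k^2\le C\tau^2\lambda^4.$$
Away from the axis, $B_k=o(\lambda^2)$. Hence $\|B_k\|_{L^2}=o(\lambda^2)$.

Finally, $A_kA_l-B_kB_l$ is a first-order expression whose coefficients tend to zero, because $A_{k,0}\to0$ smoothly. Lemma 5.2 completes the proof. ∎

## 6. Convexity of the width

Choose a bad point $x_*$ with $\mathfrak r(x_*)\ge\frac12M\ell(x_*)^{3/4}$. Then $\mathfrak r(x_*)\asymp\lambda(x_*)$, and $x_*$ is within distance $C\lambda$ of the core. By symmetry assume $t(x_*)\le1/2$.

Rescale so that $t(x_*)=1$, and put $\lambda_*=\mathfrak r(x_*)\to0$. The $t$-interval converges to $I=(0,t_\infty)$, with $2\le t_\infty\le\infty$, and $\ell\to t(1-t/t_\infty)$. The choice of $x_*$ gives
$$\lambda\le C\lambda_*\ell^{3/4}.\tag{6.1}$$
Normalize $y_0$ so that $y_0\to t$.

Set $\hat P=\hat U-y\hat H$. This tensor does not depend on the additive constant in $y_0$. Push forward by $(y,w)$ the measures with densities
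$$\lambda_*^{-4}|\hat H|^2,\qquad\lambda_*^{-4}\langle\hat H,\hat P\rangle,\qquad\lambda_*^{-4}|\hat P|^2.$$
By Lemma 5.3 they subconverge near the axis to measures $T,J,\mu$. By Lemmas 4.1 and 5.1, the limits are supported on $w=0$, so we regard them as measures on $I$. They satisfy
$$\begin{pmatrix}T&J\\J&\mu\end{pmatrix}\ge0.\tag{6.2}$$
On a piece $I_s$ with $\ell\asymp s$, scaling Lemma 5.3(2) and using (6.1) gives
$$T(I_s)\le Cs^2,\qquad\mu(I_s)\le Cs^4.\tag{6.3}$$

**Proposition 6.1.** As distributions on $I$,
$$4J+\mu'=0,\qquad(3T+J')'=0.$$

*Proof.* Define
$$a=|\nabla y|^2-1=A_1,\qquad b=\langle\nabla y,\nabla w\rangle=A_2-yA_1,$$
$$c=|\nabla w|^2-2w=A_3-2yA_2+y^2A_1.$$
Up to negligible terms, $\Delta y=0$ and $\Delta w=4-a$. Introduce the operators
$$E=2w\partial_w+4,\qquad L=\partial_y^2+E\partial_w.$$
Thus $L$ is the Euclidean Laplacian on functions of $(t,r^2/2)$.

For a test function $F$, let $\mathbf m(F),\mathbf a(F),\mathbf b(F),\mathbf c(F)$ be $\lambda_*^{-4}$ times $[F],[Fa],[Fb],[Fc]$, respectively. The divergence theorem for $F\nabla y$ and $F\nabla w$ gives, up to $o(1)$,
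$$\mathbf m(F_y)+\mathbf a(F_y)+\mathbf b(F_w)=0,$$
$$\mathbf m(EF)-\mathbf a(F)+\mathbf b(F_y)+\mathbf c(F_w)=0.$$
Apply the first identity to $EF$ and the second to $F_y$, and subtract:
$$\mathbf a\big((E+1)F_y\big)+\mathbf b\big((EF)_w-F_{yy}\big)-\mathbf c(F_{yw})=o(1).\tag{6.4}$$

The difference $\Delta F-LF$ is linear in $a,b,c$, up to negligible terms. By Lemma 5.3(3), we may therefore replace $\Delta F$ by $LF$ when testing (5.3). Test against $F$, $yF$ and $y^2F$, and use $L(yF)=yLF+2F_y$. This gives
$$\begin{aligned}
\mathbf a(LF)&\approx2T(F),\\
\mathbf b(LF)&\approx2J(F)+2\mathbf a(F_y),\\
\mathbf c(LF)&\approx2\mu(F)+4\mathbf b(F_y)-2\mathbf a(F).
\end{aligned}\tag{6.5}$$
Here $\approx$ allows an error $o(1)+O(\|F\|_1)$, where $\|F\|_1=\int|F(t,r^2/2)|\,dx$. The second error comes from $\mathrm{Ric}(g_0)-\Lambda g_0$. Its constant is uniform over compact subintervals of $I$.

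Given a test function $G$, set
$$F=LG-2G_w,\qquad N=EG_w-G_{yy}.$$
The commutation rule $\partial_wE=(E+2)\partial_w$ yields
$$\begin{aligned}
F_{yw}&=LG_{yw},\\
(EF)_w-F_{yy}-4G_{yyw}&=LN,\\
(E+1)F_y+2G_{yw}+2N_y&=L(E-1)G_y.
\end{aligned}$$
Use these three identities with (6.5) to eliminate $\mathbf c$, then $\mathbf b$, then $\mathbf a$ from (6.4). In the limit,
$$\big|T((E-1)G_y)+J(N)-\mu(G_{yw})\big|\le C\big(\|(E-1)G_y\|_1+\|N\|_1+\|G_{yw}\|_1\big).$$

Let $\psi$ be a cutoff equal to one near zero, and let $\varphi\in C_c^\infty(I)$. Take
$$G=\varphi(y)\psi(w/\tau)\qquad\text{or}\qquad G=w\varphi(y)\psi(w/\tau).$$
The integrands on the right are $O(\tau^{-1})$ and are supported on a set of volume $O(\tau^2)$. Letting $\tau\to0$ gives, respectively,
$$3T(\varphi')-J(\varphi'')=0,\qquad4J(\varphi)-\mu(\varphi')=0.\qquad∎$$

**Corollary 6.2.** $T=0$.

*Proof.* Proposition 6.1 gives $\mu''=12T-c_0$ for a constant $c_0$. Test against a bump function on a piece of size $s$ near $t=0$. By (6.3), $|c_0|s\le Cs^2$. Hence $c_0=0$.

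So $\mu$ is a nonnegative convex function, and (6.3) gives $\mu\le C\ell^3$. The absolutely continuous part of (6.2) now says
$$(\mu')^2\le\tfrac43\mu\,\mu''_{\rm ac}.$$
Therefore, for every $\tau>0$,
$$\big((\mu+\tau)^{1/4}\big)''=\tfrac14(\mu+\tau)^{-7/4}\big((\mu+\tau)\mu''-\tfrac34(\mu')^2\big)\ge0.$$
Thus $\mu^{1/4}$ is convex, with $0\le\mu^{1/4}\le C\ell^{3/4}$. It vanishes at $t=0$. It also vanishes at $t_\infty$ if that is finite, and grows sublinearly otherwise. In either case $\mu=0$, and so $T=0$. ∎

Since $H_0\to0$, Corollary 6.2 and Cauchy–Schwarz give
$$\int_{\{t\in I',\ \varrho\le R\lambda_*\}}|\nabla^2y|=o(\lambda_*^4)\tag{6.6}$$
for every compact $I'\subset I$ and every fixed $R$.

## 7. Proof of Theorem 2

It remains to pass from the integral estimate (6.6) to the single point $x_*$. We use the following observation.

**(O)** If $X$ is rescaled about a core point at a scale $s$ with $\lambda/s\to0$ and $s/\ell\to0$, the limit is $(\mathcal C,o)$.

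Indeed, by Lemma 4.1 the chart converges to a locally isometric copy of $\mathcal C\setminus\{r=0\}$. By Lemma 3.2 its complement has dimension at most one. By (F3) the limit is its metric completion.

Choose a smooth nonincreasing function $\psi\ge0$, constant near zero and supported in $[0,1]$, with $\int_{\mathbb R^5}\psi(|x|)\,dx=1$. Define
$$\Theta(x)=\lambda_*^{-5}\int_X\psi\big(d(x,x')/\lambda_*\big)\,dx'.$$
This is a weighted average of volume ratios at $x$.

Differentiate in $x$ and integrate by parts in $x'$. The first variation formula gives, almost everywhere,
$$\langle\nabla\Theta,\nabla y\rangle(x)=\lambda_*^{-6}\int\psi'\Big(\frac d{\lambda_*}\Big)\Big(\int_{\gamma_{xx'}}\nabla^2y(\dot\gamma,\dot\gamma)\Big)dx'+\lambda_*^{-5}\int\psi\Big(\frac d{\lambda_*}\Big)\Delta y\,dx'.$$
Here $\gamma_{xx'}$ is the minimizing geodesic, which lies in the regular set for almost every pair. The segment inequality then gives
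$$\int_{B_{\lambda_*}}|\langle\nabla\Theta,\nabla y\rangle|\le C\int_{B_{10\lambda_*}}|\nabla^2y|.\tag{7.1}$$

**Claim.** There is $R$ such that, for each $\kappa\in(0,1/10)$ and all large $i$, some point of $B_{R\lambda_*}(x_*)$ has $\Theta\le|\Gamma|^{-1}+2\kappa$.

*Proof.* Let $\Phi:\mathbb R\to[0,1]$ be smooth, equal to one below $|\Gamma|^{-1}+\kappa$ and zero above $|\Gamma|^{-1}+2\kappa$. Over a compact subinterval of $(0,3/2]$, the function $\Phi(\Theta)$ is supported in $\varrho\le C\lambda_*$, with $C$ independent of $\kappa$ and of the subinterval. This is because elsewhere the ball of radius $\lambda_*$ is almost Euclidean.

If the claim fails for a sufficiently large fixed $R$, then $\Phi(\Theta)=0$ for $1\le t\le1+\lambda_*$.

Fix a small $t_1$. Let $\varphi(t)$ rise linearly from $0$ to $1$ on $[t_1,2t_1]$, equal one on $[2t_1,1]$, and fall to zero on $[1,1+\lambda_*]$. Apply the divergence theorem to $\varphi\,\Phi(\Theta)\nabla y$. By (6.6) and (7.1),
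$$\frac1{t_1}\int_{t_1<t<2t_1}\Phi(\Theta)\langle\nabla t,\nabla y\rangle=o(\lambda_*^4).\tag{7.2}$$

On this interval $\lambda\le Ct_1^{3/4}\lambda_*$. By (O), if $t_1$ is small enough, then $\Phi(\Theta)=1$ on a subset of volume at least $c_\kappa t_1\lambda_*^4$ for large $i$. The constant $c_\kappa>0$ is independent of $t_1$.

With $v=y-\tilde y_0$, we also have
$$\langle\nabla t,\nabla y\rangle\ge\tfrac12-C|\nabla v|-C1_{\mathcal K},\qquad\int_{t_1<t<2t_1}\big(|\nabla v|^2+1_{\mathcal K}\big)\le Ct_1^4\lambda_*^4,$$
by Lemma 5.1 and (6.1). The support of $\Phi(\Theta)$ over this interval has volume at most $Ct_1\lambda_*^4$. By Cauchy–Schwarz, the left side of (7.2) is at least
$$\big(c_\kappa/2-Ct_1^{3/2}\big)\lambda_*^4.$$
For small $t_1$ this contradicts (7.2). ∎

Let $(Z,x_\infty)$ be a limit of $(X,d/\lambda_*,x_*)$. By (O), its tangent cone at infinity is $\mathcal C$. Hence all volume ratios in $Z$ are at least $|\Gamma|^{-1}$.

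By the claim, some point of $Z$ has $\Theta\le|\Gamma|^{-1}$. Its volume ratio therefore equals $|\Gamma|^{-1}$ at some radius, and so at all larger radii. By (F2), $Z$ is a cone. It is thus isometric to its tangent cone at infinity, $\mathcal C$.

Continuity of $\mathfrak r$ gives $\mathfrak r(x_\infty)=1$. So $x_*$ is good for large $i$, contrary to its choice.

We have shown that $M=0$ for large $i$, along every sequence with $\delta\to0$. Statement (3.2) now proves Theorem 2. ∎

## 8. Proof of Theorem 1

Let $p\in\mathcal S^1_\Gamma$. Suppose $q_i\in\mathcal S^1_\Gamma\setminus\{p\}$ and $d_i=d(p,q_i)\to0$. We check that the pairs $(p,q_i)$ satisfy the hypotheses of Theorem 2 with $\delta\to0$.

At $p$, this is uniqueness of the tangent cone. Both $p$ and $q_i$ have density $|\Gamma|^{-1}$, and $V(q_i,s)\to V(p,s)$ for each fixed $s$. By monotonicity,
$$V(q_i,s)\to|\Gamma|^{-1}\qquad\text{uniformly for }0<s\le\sqrt{d_i}.$$
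Thus every limit of $(X,d/s_i,q_i)$ with $s_i\le d_i$ is a cone based at a vertex. For $s_i=d_i$, the limit is $(\mathcal C,o)$.

If the hypothesis failed at smaller scales, continuity in the scale would produce such a cone at any sufficiently small positive distance from $(\mathcal C,o)$. This contradicts (H1).

The singular points near $p$ lie in two thin conical regions, around the two half-axes of the tangent cone. Suppose $\mathcal S^1_\Gamma$ accumulates at $p$ in one of them, and choose $q_i\to p$ there. For large $i$, the spindle from $p$ to $q_i$ contains all singular points of that region sufficiently near $p$. By (3.2) and (H3), they form a geodesic in $\mathcal S^1_\Gamma\cap\mathcal R_{\rm orb}$ ending at $p$.

If this happens in both regions, the two geodesics and $p$ form an arc in $\mathcal S^1_\Gamma$, and (H3) applies at $p$ as well. This proves part 1.

In particular, every point of $\mathcal S_{\rm orb}\cap\mathcal S^1_\Gamma$ is isolated in that set. Since $X$ is separable, the set is countable. There are only countably many groups $\Gamma$ up to conjugacy, and $\mathcal S^0$ is countable by (H2). Hence $\mathcal S_{\rm orb}$ is countable. ∎

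## References

[An] M. Anderson, *Ricci curvature bounds and Einstein metrics on compact manifolds*, J. Amer. Math. Soc. 2 (1989); *Convergence and rigidity of manifolds under Ricci curvature bounds*, Invent. Math. 102 (1990).

[BKN] S. Bando, A. Kasue, H. Nakajima, *On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth*, Invent. Math. 97 (1989).

[BH] O. Biquard, H.-J. Hein, *The renormalized volume of a 4-dimensional Ricci-flat ALE space*, J. Differential Geom. 123 (2023).

[CC] J. Cheeger, T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996); *On the structure of spaces with Ricci curvature bounded below I–III*, J. Differential Geom. 46 (1997), 54 (2000).

[CJN] J. Cheeger, W. Jiang, A. Naber, *Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below*, Ann. of Math. 193 (2021).

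[CN] J. Cheeger, A. Naber, *Regularity of Einstein manifolds and the codimension 4 conjecture*, Ann. of Math. 182 (2015).

[CT] J. Cheeger, G. Tian, *On the cone structure at infinity of Ricci flat manifolds with Euclidean volume growth and quadratic curvature decay*, Invent. Math. 118 (1994).

[Co] T. Colding, *Ricci curvature and volume convergence*, Ann. of Math. 145 (1997).

[GKR] K. Grove, H. Karcher, E. Ruh, *Group actions and curvature*, Invent. Math. 23 (1974).

[HO] Y. Huang, T. Ozuch, *Regularity of Einstein 5-manifolds via 4-dimensional gap theorems*, arXiv:2512.21317.

[J] R. Jiang, *Cheeger-harmonic functions in metric measure spaces revisited*, J. Funct. Anal. 266 (2014).

[JN] W. Jiang, A. Naber, *$L^2$ curvature bounds on manifolds with bounded Ricci curvature*, Ann. of Math. 193 (2021).

[LN] N. Li, A. Naber, *Quantitative estimates on the singular sets of Alexandrov spaces*, Peking Math. J. 3 (2020).

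[St] E. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton, 1970.

[S] J. Streets, *Asymptotic curvature decay and removal of singularities of Bach-flat metrics*, arXiv preprint, August 2007.

[T] G. Tian, *On Calabi's conjecture for complex surfaces with positive first Chern class*, Invent. Math. 101 (1990).
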